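\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\zz}{\mathbb Z}
\newcommand{\lie}{\mathfrak}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\bb}{\mathbf b}
\newcommand{\bs}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\wk}[1]{[\![#1]\!]}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[The maximal theorem on homogeneous manifolds]{The Hardy--Littlewood maximal theorem on homogeneous manifolds with a spectral gap}
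\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hardy--Littlewood maximal function; nondoubling spaces; exponential growth groups; homogeneous manifolds}

\begin{document}

\begin{abstract}
Let $X$ be a connected homogeneous Riemannian manifold whose Laplacian has a spectral gap. We prove that the centred Hardy--Littlewood maximal operator of $X$ is of weak type $(1,1)$. In particular, this holds for every left-invariant Riemannian metric on every connected Lie group which is nonamenable or nonunimodular. The result extends the theorems of Str\"omberg for symmetric spaces and of Anker, Damek and Yacoub for harmonic $NA$ groups, and needs no assumption on the curvature. We also prove that the $L^p$ norms of the ball averages decay exponentially for $1<p<\infty$.
\end{abstract}

\maketitle

\section{Introduction}

On a doubling space, the maximal theorem of Hardy and Littlewood follows from a covering lemma for balls. That argument is lost on Lie groups of exponential growth. Much of the real-variable theory on such groups has therefore been built on substitutes for balls: the rectangles of \cite{GGHM,GS}, the Calder\'on--Zygmund sets of \cite{HS,He}, and the admissible cylinders which De Mari, Levi, Monti and Vallarino \cite{DLMV} attach to the flow of a left-invariant vector field. Each of these families has a maximal operator of weak type $(1,1)$.

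This paper is about the balls themselves. Let $X$ be a connected Riemannian manifold which is \emph{homogeneous}, that is, whose isometry group is transitive. We use the Riemannian distance $d$ and the Riemannian measure, and set
\[
A_rf(x)=\frac1{\vol B(x,r)}\int_{B(x,r)}f,\qquad \mathcal Mf=\sup_{r>0}A_r|f|.
\]

\begin{defn}
We say that $X$ has a \emph{spectral gap} if there is $\lambda>0$ such that $\|\nabla f\|_2^2\ge\lambda\|f\|_2^2$ for every $f\in C_c^\infty(X)$.
\end{defn}

On symmetric spaces of noncompact type, Clerc and Stein \cite{CS} proved that $\mathcal M$ is bounded on $L^p$ for $p>1$, and Str\"omberg \cite{St} proved that it is of weak type $(1,1)$. Anker, Damek and Yacoub \cite{ADY} obtained the weak type estimate on harmonic $NA$ groups. There are analogous results on homogeneous trees \cite{RT,NT}, and results on Gromov hyperbolic spaces and groups \cite{CMS,FN}. The problem for general invariant metrics on Lie groups and their homogeneous spaces is discussed by Fujiwara and Nevo \cite{FN}. For solvable groups it goes back to Gaudry, Giulini, Hulanicki and Mantero \cite{GGHM}, who asked whether the weak type estimate holds for \emph{some} left-invariant Riemannian metric. Fujiwara \cite{Fu} recently showed that on the unimodular group $\mathrm{Sol}$ it holds for none.

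We show that a spectral gap is all that is needed.

\begin{thm}\label{main}
Let $X$ be a connected homogeneous Riemannian manifold with a spectral gap. Then $\mathcal M$ is of weak type $(1,1)$, and hence bounded on $L^p(X)$ for $1<p\le\infty$.
\end{thm}

\begin{cor}\label{groups}
Let $H$ be a connected Lie group which is nonamenable or nonunimodular. Then $\mathcal M$ is of weak type $(1,1)$ for every left-invariant Riemannian metric on $H$.
\end{cor}

Thus the question of \cite{GGHM} has a positive answer, for all metrics, on every nonunimodular solvable group. To our knowledge, even the $L^p$ bounds are new in this generality. The proof also gives the following estimate.

\begin{thm}\label{decay}
Let $X$ be as in Theorem \ref{main} and $1<p<\infty$. There are $c_p,C_p>0$ such that $\|A_r\|_{L^p\to L^p}\le C_pe^{-c_pr}$ for every $r>0$.
\end{thm}

The proofs in \cite{St,ADY} use a precise description of the balls, which is not available here. Moreover, the volume of a large ball may be carried by geodesics that change direction several times. We cover the ball by images of maps of bounded complexity, and compare their Jacobians with the volume of the ball without computing either. We then cover these images by tubes around the orbits of a flow.

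Several ideas come from earlier work. Following a flow which expands the measure is modelled on Str\"omberg's use of horospherical coordinates, and the tubes resemble the cylinders of \cite{DLMV}. Domination by a random walk was used on trees in \cite{RT}. Splitting a function according to its size at each radius is as in \cite{NT,FN}. Estimating volumes by rescaled Jacobians is in the spirit of \cite{NSW,Yo}, and asymptotic norms were used for reductive groups in \cite{AM}.

The paper is organized as follows. In Section \ref{sec:prel} we pass to a solvable group and single out the directions of maximal growth. Section \ref{sec:runs} describes the paths that follow one such direction. Section \ref{sec:vol} contains the volume estimates and the proof of Theorem \ref{decay}. In Section \ref{sec:flow} we prove a weak type estimate along a flow. In Section \ref{sec:proof} we complete the proof of Theorem \ref{main} and discuss its hypotheses.

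The letters $c,C$ denote positive constants which depend only on $X$ and may vary from one occurrence to the next. Further dependence is shown by a subscript, as in $C_k$, while numbered constants are fixed. We write $a\lesssim b$ for $a\le Cb$, and $a\approx b$ if $a\lesssim b\lesssim a$.

\section{Preliminaries and notation}\label{sec:prel}

From now on $X$ is as in Theorem \ref{main} and $o\in X$ is fixed. All groups carry a left Haar measure, and $|E|$ is the measure of a set $E$. Convolution is that of measures, so that $f*k(x)=\int f(y)k(y^{-1}x)\,dy$.

\subsection{A solvable model}
A solvable Lie group is \emph{completely solvable} if its adjoint representation is triangular over $\R$. The following reduction is a form of one due to Cornulier \cite{Co}.

\begin{prop}\label{model}
There exist a simply connected completely solvable group $G$, a torus $T\subset\operatorname{Aut}(G)$, a closed connected subgroup $P$ of $G\rtimes T$, a solvable Lie group $P'$ acting properly, cocompactly and isometrically on $X$, and a proper homomorphism $\rho\colon P'\to P$, such that:
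\begin{enumerate}[label=(\roman*)]
\item $PT=G\rtimes T$, and the projection $\theta\colon P\to T$ has dense image;
\item the image $P_0$ of the identity component of $P'$ contains the commutator subgroup of $G\rtimes T$;
\item $P=P_0F=\rho(P')F_0$, where $F$ is a central subgroup of $G\rtimes T$ and $F_0\subset F$ is compact and symmetric.
\end{enumerate}
\end{prop}

\begin{proof}
Let $H$ be the identity component of the isometry group. Write its universal cover as $\tilde H=S\rtimes L$, with $S$ solvable and $L$ semisimple. Let $S_0$ be the product of $S$ and an Iwasawa subgroup $AN$ of $L$. The centre of $L$ has a finite index subgroup $\zz^l$ which is central in $\tilde H$, and $S_0\times\zz^l$ is closed and cocompact. It meets the kernel of $\tilde H\to H$ in a subgroup $\Gamma$ of finite index in that kernel. Put $P'=(S_0\times\zz^l)/\Gamma$ and $S_1=S_0\times\R^l$.

Decompose the complexified Lie algebra of $S_1$ into root spaces for a Cartan subalgebra. The roots integrate to characters $\psi\colon S_1\to\mathbb C^*$. Let $\theta(x)$ be the automorphism acting on each root space by $\psi(x)/|\psi(x)|$, and let $T$ be the closure of $\theta(S_1)$. This torus acts trivially on $S_1/[S_1,S_1]$ and on the centre of $S_1$, and $\theta$ is trivial on that centre. Then $G_1=\{x\theta(x)^{-1}:x\in S_1\}$ is a simply connected completely solvable normal subgroup of $S_1\rtimes T=G_1\rtimes T$. Its centre is a vector group containing $\Gamma$. Let $G$ be the quotient of $G_1$ by the span of $\Gamma$, and let $P$ and $F$ be the images of $S_1$ and $\R^l$ in $G\rtimes T$. Since $\Gamma$ is cocompact in its span, the assertions follow.
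\end{proof}

We write $p=\bar p\,\theta(p)$, with $\bar p\in G$. The map $p\mapsto\bar p$ is proper and sends Haar measure to Haar measure. For $p\in P$ put
\[
\cO(p)=\{p'o:\ p\in\rho(p')F_0\},\qquad |p|=C+d(o,\cO(p)).
\]
The sets $\cO(p)$ have uniformly bounded diameter, and $|p_1^{-1}p_2|=d(\cO(p_1),\cO(p_2))+O(1)$. We take $C$ so large that $|\cdot|$, which is symmetric, is subadditive. Let $P(r)=\{p:|p|\le r\}$ and $V(r)=|P(r)|$. For large $r$ we have $V(r)\approx V(r+1)\approx\vol B(o,r)$.

Choose a measurable $\iota\colon X\to P$ with $d(x,\cO(\iota(x)))\le C$. Given $f\ge0$ on $X$, let $\tilde f(p)$ be its integral over $\{x:|\iota(x)^{-1}p|\le C\}$. Then $\|\tilde f\|_q\lesssim\|f\|_q$ for $1\le q\le\infty$, and for large $r$
\begin{equation}\label{transfer}
A_rf(x)\lesssim V(r)^{-1}\tilde f*\one_{P(r+C')}(p)\qquad\text{if }|\iota(x)^{-1}p|\le C .
\end{equation}
So estimates for averages over large balls pass from $P$ to $X$.

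A sequence $p_0,\dots,p_t$ in $P$ is \emph{shadowed} if there is a $1$-Lipschitz curve $x\colon[0,t]\to X$ with $d(x(i),\cO(p_i))\le C$. The next lemma is the only place where we use that the metric is Riemannian.

\begin{lem}\label{perturb}
Let $p_0,\dots,p_t$ be shadowed, let $Y_i$ be vectors of norm at most $1$ in the Lie algebra of $P_0$, and let $0\le\eta\le1$. If $w^\pm=\prod_{i=0}^{t-1}\exp(\pm\eta\Ad(p_i)Y_i)$, then
\[
|p_0^{-1}w^+p_t|+|p_0^{-1}w^-p_t|\le2t+C(1+\eta^2t).
\]
\end{lem}

\begin{proof}
Write $p_i\in\rho(p_i')F_0$, lift $Y_i$ to a bounded vector $Y_i'$ of the Lie algebra of $P'$, and put $K_i=\Ad(p_i')Y_i'$. As a Killing field, $K_i$ is bounded on $x([i,i+1])$. Consider the two curves given on $[i,i+1]$ by
\[
s\mapsto\exp(\pm\eta K_0)\cdots\exp(\pm\eta K_{i-1})\exp(\pm\eta(s-i)K_i)\,x(s).
\]
They go from near $\cO(p_0)$ to near $\cO(w^\pm p_t)$. Their speeds are $|\dot x\pm\eta K_i|$, and by the parallelogram law these add up to at most $2+C\eta^2$.
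\end{proof}

\begin{defn}
A \emph{path} of length $t\in\mathbb N$ is a sequence $\gamma(i)=\tau(\bar p_i)$, $0\le i\le t$, where $\tau\in T$, $p_0=1$ and $|p_i^{-1}p_j|\le j-i+C_1$ for $i\le j$. We let $E_t\subset G$ be the set of endpoints of such paths.
\end{defn}

We fix $C_1$ so that, by following a geodesic of $X$, every $p\in P(t)$ is the last term of a shadowed sequence of this kind. A piece $j\mapsto\gamma(i)^{-1}\gamma(i+j)$ of a path is again a path. If $f\geq 0$ is a function on $P$ and $\bar f$ is its push-forward to $G$, then
\begin{equation}\label{transfer2}
f*\one_{P(r)}(p)\le\bar f*\one_{E_r}(\bar p).
\end{equation}
We shall also use $\ell(g)=\sup\{|p|:\bar p=\tau(g)\text{ for some }\tau\in T\}$. This function is subadditive and locally bounded on $G$.

\subsection{Weights}
Let $n=\dim G$ and $N=[G,G]$. Fix a $T$-invariant Euclidean norm on $\lie g$ and a compact symmetric neighbourhood $U$ of the identity in $G$. Put
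\[
W(\mu)=\{\exp H:\ H\in\lie n,\ |H|\le e^\mu\}.
\]
The eigenvalues of $\Ad(g^{-1})$ are $e^{\alpha_1(g)},\dots,e^{\alpha_n(g)}$, where the \emph{weights} $\alpha_i\colon G\to\R$ are homomorphisms. They are $T$-invariant, so they extend to $G\rtimes T$. We identify them with their differentials. If $\delta=\sum\alpha_i$, then $|Eg|=e^{\delta(g)}|E|$, both in $G$ and in $P$.

The spectral gap implies that $\delta\ne0$. Otherwise $P'$ would be amenable and unimodular. For each compact $K\subset P'$ there would be a compact set $E$ of positive measure with $|EK|\le2|E|$. Given $s$ and taking $K$ large, the function $(1-d(\cdot,Eo)/s)_+$ would have Rayleigh quotient $O(s^{-2})$.

Take a $T$-fixed vector on which no nonzero weight vanishes. The generalized kernel of its adjoint action is a $T$-invariant Cartan subalgebra $\lie q$. We have the decomposition into generalized weight spaces $\lie g=\lie q\oplus\bigoplus_{\alpha\ne0}\lie g_\alpha$, with $\lie g_\alpha\subset\lie n$. Put $Q=\exp\lie q$ and $\lie m=\lie q\cap\lie n$. The groups $N$ and $Q$ are nilpotent, and $G=NQ$.

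On the span of the weights we use the norm $\|\chi\|=\sup_p\chi(p)/|p|$. Define
\[
\Sigma=\Big\{\sum_{i\in I}\alpha_i:\ I\subset\{1,\dots,n\}\Big\},\qquad h=\max_{\sigma\in\Sigma}\|\sigma\|>0,\qquad\Sigma_0=\{\beta\in\Sigma:\|\beta\|=h\},
\]
and put $v(r)=e^{-hr}V(r)$.

\begin{lem}\label{convex}
If $\chi\ne\chi'$ have norm at most $h$, then $\|\chi+\chi'\|<2h$.
\end{lem}

\begin{proof}
We may assume that $\chi+\chi'\ne0$. The weights vanish on $F$, so the Lie algebra of $P_0$ contains a unit vector $Y$ with $b=(\chi-\chi')(Y)>0$. Apply Lemma \ref{perturb}, with $Y_i=Y$, to a shadowed sequence from $1$ to $p\in P(t)$. We get
\[
(\chi+\chi')(p)+b\eta t=\chi(w^+p)+\chi'(w^-p)\le2ht+C(1+\eta^2t).
\]
Applying this to high powers of a given element, we obtain $\|\chi+\chi'\|\le2h-b\eta+C\eta^2$. Now take $\eta$ small.
\end{proof}

\begin{defn}
A \emph{$\beta$-run} is a path together with an element $\beta\in\Sigma_0$. If the path has length $t$ and endpoint $g$, the \emph{excess} of the run is $ht-\beta(g)$. A run is \emph{clean} if its excess is at most $C_2$.
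\end{defn}

The excess is additive and lies between $-C$ and $2ht+C$. So the pieces of a run of excess $\mu$ have excess at most $\mu+C$. If $C_2$ is large, a run of excess at most $\mu$, where $\mu\ge1$, can be cut into $O(\mu)$ clean runs. The sequence $\sup_{E_t}\beta$ is subadditive with asymptotic slope $h$, so it is at least $ht$. Hence, if $C_2$ is large, there are shadowed clean $\beta$-runs of every length. We fix such a $C_2$.

By Lemma \ref{convex} there is $c_0>0$ such that every $\beta$-run of length $t$, excess at most $\mu$ and endpoint $g$ satisfies
\begin{equation}\label{cone}
(\beta-\sigma)(g)=2\beta(g)-(\beta+\sigma)(g)\ge2c_0ht-2\mu-C,\qquad\sigma\in\pm\Sigma,\ \sigma\ne\beta.
\end{equation}
Taking $\sigma=\beta-\delta$, we see that this lower bound holds for $\delta(g)$. If $\alpha$ is a nonzero weight, one of $\beta\mp\alpha$ belongs to $\Sigma$, and then the bound holds for $\pm\alpha(g)$. Only one of these can occur, since there are long clean runs. We call $\alpha$ positive or negative accordingly. A sum $\sum_{i\in I}\alpha_i$ equals $\beta$ exactly when it contains all the positive weights and no negative one.

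Let $\lie n_+$ and $\lie n_-$ be the sums of the positive and of the negative weight spaces. They depend on $\beta$, which will be clear from the context. They are subalgebras, and the corresponding groups $N_\pm$ are normalized by $QT$. The splitting $\lie n=\lie n_+\oplus\lie m\oplus\lie n_-$ is compatible with the lower central series of $\lie n$. So the product map $N_+\times\exp\lie m\times N_-\to N$ is polynomial with polynomial inverse, and every $g\in G$ is uniquely
\[
g=g^+g^0g^-,\qquad g^\pm\in N_\pm,\quad g^0\in Q.
\]
If $w=g_1^-g_2^+$, then $w^0\in\exp\lie m$ and
\begin{equation}\label{product}
(g_1g_2)^+=g_1^+\,g_1^0w^+(g_1^0)^{-1},\quad(g_1g_2)^0=g_1^0w^0g_2^0,\quad(g_1g_2)^-=(g_2^0)^{-1}w^-g_2^0\,g_2^-.
\end{equation}
The space $G/N_-\cong N_+Q$ has an invariant measure, and right translation by $q\in Q$ multiplies it by $e^{\beta(q)}$. We give $N_-$ and its cosets the left-invariant Riemannian metric. We write $B_-(s)$ for the ball of radius $s$ at the identity of $N_-$, and $B_-=B_-(1)$.

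\subsection{Two general tools}
A set or map is \emph{definable} if it is first-order definable, with real parameters, in $(\R,+,\cdot,<,\exp)$. This structure is o-minimal by Wilkie's theorem \cite{Wi}. We use the following consequences \cite[Chapters 3 and 6]{vdD}. The members of a definable family are unions of a bounded number of cells, and so have boundedly many isolated points. Definable maps are $C^1$ off a closed null set. Definable families of surjections have definable families of sections. By \eqref{product}, the group law of $G$ and the maps $g\mapsto g^\pm,g^0$ are definable.

\begin{lem}\label{area}
Let $\Psi\colon\R^l\to\R^j$, $j\le l$, be smooth and definable, and let $\omega$ be a smooth volume form on $\R^j$. In arbitrary linear coordinates, write $\Psi^*\omega=\sum_IJ_I\,dx_I$. Let $(\Omega,\phi)$ range over a definable family of compact sets and positive continuous functions. Put $\phi^\Psi(y)=\max\{\phi(x):x\in\Omega,\ \Psi(x)=y\}$, with $\max\emptyset=0$. Then
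\[
c\sup_{I,\,x_{I^c}}\int\one_\Omega\,\phi\,|J_I|\,dx_I\le\int\phi^\Psi|\omega|\le C\sum_I\int_{\R^j}\max_{x\in\Omega,\ x_I=\xi}\phi(x)|J_I(x)|\,d\xi,
\]
where $c$ and $C$ depend only on $\Psi$ and on the family.
\end{lem}

\begin{proof}
For the restriction of $\Psi$ to an affine $j$-plane, each point has boundedly many regular preimages. The area formula gives the first inequality. For the second, choose a definable section $\varsigma\colon\Psi(\Omega)\to\Omega$ with $\phi\circ\varsigma=\phi^\Psi$. Almost everywhere $\omega=\varsigma^*\Psi^*\omega=\sum_I(J_I\circ\varsigma)\,d\varsigma_I$. Apply the area formula to the maps $\varsigma_I$, which also have boundedly many regular preimages.
\end{proof}

Secondly, we add functions in weak $L^1$ by means of
\begin{equation}\label{SW}
\Big\|\sum_{i=1}^Jf_i\Big\|_{1,\infty}\lesssim\log(2J)\sum_{i=1}^J\|f_i\|_{1,\infty},\qquad\Big\|\sum_{i=1}^\infty f_i\Big\|_{1,\infty}\lesssim\sum_{i=1}^\infty i^2\|f_i\|_{1,\infty}.
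\end{equation}
The first inequality is due to Stein and Weiss \cite{SW}, and the second is elementary.

\section{Runs and boxes}\label{sec:runs}

In this section $\beta\in\Sigma_0$ is fixed. We show that a run of small excess stays close to $Q$. We then describe the part of $Q$ that runs can reach.

\subsection{The components of a run}

\begin{lem}\label{run}
Let $\gamma$ be a $\beta$-run of length $t$ and excess at most $\mu$, where $\mu\ge1$, and let $g\in\gamma(t)U$. Then $g^\pm\in W(C\mu)$, $|\log g^0|\le e^{C\mu}(1+t)^n$, and
\[
\|\Ad(g^0)|_{\lie n_+}\|+\|\Ad(g^0)^{-1}|_{\lie n_-}\|\le e^{C\mu-ct}.
\]
\end{lem}

\begin{proof}
We regard the element of $U$ as one more step of $\gamma$. The steps $\xi_i=\gamma(i)^{-1}\gamma(i+1)$ are bounded, and $\gamma(i+1)^-=(\gamma(i)^-\xi_i)^-$. Let $(\lie n^j)$ be the lower central series of $\lie n$. Write $\gamma(i)^-=\exp(y_i^1)\exp(y_i^2)\cdots$, with $y_i^j$ in a fixed complement of $\lie n_-\cap\lie n^{j+1}$ in $\lie n_-\cap\lie n^j$. Since $N$ acts trivially on $\lie n^j/\lie n^{j+1}$, in this quotient we have
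\[
y_{i+1}^j=\Ad(\xi_i^{-1})y_i^j+O\big((1+|y_i^1|+\dots+|y_i^{j-1}|)^C\big).
\]
The linear maps in this recursion are bounded and simultaneously triangular, and their diagonal entries are given by negative weights. By \eqref{cone}, a product of $l$ consecutive ones has norm at most $(1+l)^ne^{C\mu-cl}$. Induction on $j$ gives $|y_i^j|\le e^{C\mu}$. The same argument for the reversed sequence, with $N_+$ and $N_-$ exchanged, bounds $g^+$.

By \eqref{product}, $g^0$ is then a product of $t+1$ elements of $Q$ with logarithms of norm at most $e^{C\mu}$. This gives the bound for $\log g^0$. The last estimate follows from that bound and \eqref{cone}.
\end{proof}

Put $P_Q=P\cap QT$. As $P=N_+P_QN_-$, the group $P_Q$ is connected, $P_QT=QT$, and $\theta(P_Q)$ is dense in $T$.

\begin{defn}
A continuous curve $p\colon[0,1]\to P_Q$ with $p(0)=1$ is \emph{efficient} if
\[
h|p(s)^{-1}p(s')|\le\beta(p(s)^{-1}p(s'))+C_3,\qquad s\le s'.
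\]
Its \emph{size} is $\sup_s|p(s)|$. The large constant $C_3$ is fixed in the proof of Proposition \ref{box}.
\end{defn}

Let $\gamma(i)=\bar p_i$ be a clean run of length $t$, and put $p_i^0=\gamma(i)^0\theta(p_i)\in P_Q$. By \eqref{product} and Lemma \ref{run}, the elements $p_i^{-1}\gamma(t)^+p_i^0$ are bounded. So the sequence $(p_i^0)$ can be interpolated by an efficient curve of size at most $t+C$. It is shadowed if $(p_i)$ is.

Right translation by $p_t^0$ multiplies the invariant measure of $P/N_-$ by $e^{ht+O(1)}$ and maps $P(r)$ into $P(r+t+C)$. Also, $|EN_-/N_-|\lesssim|EB_-|$ for $E\subset P$. Consequently, for large $R$,
\begin{equation}\label{mono}
e^{-hr}|P(r)N_-/N_-|\lesssim v(R)\quad\text{for }r\le R,\qquad\text{and in particular }v(R)\gtrsim1.
\end{equation}

\subsection{Boxes}
From now on $R$ is a large integer. No constant depends on it.

\begin{prop}\label{box}
There is an ellipsoid $\cB=\cB_\beta\subset\lie q$, centred at $0$ and depending on $R$, such that:
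\begin{enumerate}[label=(\roman*)]
\item $[\cB,\cB]\subset C\cB$, and $\cB$ lies between the balls of radii $1$ and $R^C$;
\item $\log g^0\in\cB$ if $g$ is the endpoint of a clean $\beta$-run of length at most $2R$;
\item $\cB$ contains the ball of radius $R^c$ of $\lie m$;
\item if $0<\eta<1$ and $R\ge C_\eta$, there is $Y_0\in C_\eta\cB$ such that all $q\in\exp(Y_0+c_\eta\cB)$ satisfy
\[
c_\eta R\le\beta(q)\le\eta hR,\qquad h\ell(q)\le\beta(q)+C.
\]
\end{enumerate}
\end{prop}

\begin{proof}
\textsc{Step 1}: construction. Let $\cS(t)$ be the set of vectors $\log\tau(\overline{p(s)})$, where $\tau\in T$, $s\in[0,1]$ and $p$ is efficient of size at most $t$. It contains any prescribed ball if $C_3$ and $t$ are large. The ellipsoid of least volume containing $\pm\cS(t)$ defines a $T$-invariant Euclidean structure on $\lie q$. Let $\mathbb F$ be the free nilpotent group of step $n$ over this Euclidean space. Give its Lie algebra the induced norm, and let $\pi\colon\mathbb F\to Q$ be the natural homomorphism. The torus acts isometrically on $\mathbb F$, and $\pi$ is equivariant. Up to isometry, $\mathbb F$ does not depend on $t$.

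Let $\cB(t)$ be the image of the unit ball under $d\pi$. Then $\cS(t)\subset\cB(t)$ and $[\cB(t),\cB(t)]\subset C\cB(t)$. An efficient curve can be cut at the first times when $\beta$ has increased by a given amount. Cutting it into $O(t)$ bounded pieces shows that $\cB(t)$ has diameter at most $t^C$. Cutting a curve of size $Kt$ into $O(K)$ curves of size at most $t$ shows, by the Campbell--Hausdorff formula, that
\begin{equation}\label{boxdoubling}
\cB(Kt)\subset C_K\cB(t).
\end{equation}
Put $\cB=\cB(3R)$. Then (i) and (ii) hold.

\textsc{Step 2}: proof of (iii). Take the sequence $(p_i^0)$ of a shadowed clean run of length $t\le R$. Perturb it as in Lemma \ref{perturb}, with $Y_i\in\lie m$ and $\eta\le t^{-1/2}$. Since $\beta$ vanishes on $\lie m$, both perturbed increments from $i$ to $j$ have length at least $j-i-C$. By the lemma, both have length at most $j-i+C$. So the perturbed sequences can be interpolated by efficient curves, and $\log w^\pm\in C\cB$. This logarithm is a polynomial in $\eta$ of degree at most $n$. Taking its linear term, we get
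\[
t^{-1/2}\sum_{i<t}\Ad(p_i^0)Y_i\in C\cB.
\]
Put $\lie m^1=\lie m$ and $\lie m^{j+1}=[\lie q,\lie m^j]$. Let $\phi$ be a linear form of norm $1$ on $\lie m$, and let $\epsilon_j$ be its norm on $\lie m^j$. Choosing $Y_i=\theta(p_i^0)^{-1}Y$ with a suitable $Y\in\lie m^j$, we find
\[
\sup_{\cB\cap\lie m}\phi\gtrsim t^{1/2}(\epsilon_j-Ct^n\epsilon_{j+1}).
\]
Let $b_j=(4n+2)^{j-n-1}$. Take the largest $j\le n$ with $\epsilon_j\ge R^{-b_j}$, and $t=\lfloor R^{4b_j}\rfloor$. The right-hand side is then at least $cR^{b_1}$, which proves (iii).

\textsc{Step 3}: filling a ball of $\mathbb F$. By John's theorem, $\cS(t)$ contains a basis $(Y_i)$ of $\lie q$ whose determinant, in the Euclidean structure of Step 1, is bounded below. Write $Y_i=\log\tau_i(\overline{p_i(1)})$ with $p_i$ efficient of size at most $t$. Define $\kappa_i(s)=\exp_{\mathbb F}\log\tau_i(\overline{p_i(s)})$ on $[0,1]$, and extend it by $\kappa_i(s+1)=\kappa_i(1)\kappa_i(s)$. Then $\exp_{\mathbb F}(-sY_i)\kappa_i(s)$ is bounded.

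By Krener's theorem \cite{Kr}, there are indices $i_1,\dots,i_l$, with $l=\dim\mathbb F$, such that $s\mapsto\prod_j\exp_{\mathbb F}(s_jY_{i_j})$ is a local diffeomorphism at some point of $(0,1)^l$. Let $f(s)=\prod_j\kappa_{i_j}(Ks_j)$. Composed with the dilation of $\mathbb F$ by $1/K$, the map $f$ converges uniformly to the previous one as $K\to\infty$. Brouwer's theorem now gives an integer $K$ and a ball $\mathcal D$ in the Lie algebra of $\mathbb F$ with the following property: the image of every continuous map $[0,1]^l\to\mathbb F$ within distance $1$ of $f$ contains $\exp\mathcal D$. The bases $(Y_i)$ range over a compact set, so $K$, the radius of $\mathcal D$ and a bound for its centre depend only on $n$.

\textsc{Step 4}: correcting the rotations. Fix a small $\epsilon>0$. There are $a_1,\dots,a_J\in P_Q$ and a continuous partition of unity $(\phi_j)$ on $T$ such that $\tau\theta(a_j)$ is $\epsilon$-close to the identity whenever $\phi_j(\tau)\ne0$. We can arrange that at most $\dim T+1$ of the $\phi_j$ are nonzero at any point. For an efficient curve $p$ of size at most $t$, put
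\[
p^\tau(s)=\prod_{j=1}^Ja_j\,p(s_{j-1})^{-1}p(s_j)\,a_j^{-1},\qquad s_j=s\,(\phi_1+\dots+\phi_j)(\tau).
\]
This is continuous in $(\tau,s)$, and $h|p^\tau(s)|\le\beta(p^\tau(s))+C$. Lift each element $a\in QT$ to $\tilde a=\exp_{\mathbb F}(\log\bar a)\theta(a)\in\mathbb F\rtimes T$, and let $\tilde p^\tau(s)$ be the same product formed with the lifts. For large $C_3$ and $t$, the set $\cS(t)$ contains the vectors $\epsilon^{-1}\log\bar a_j$. Then $\tau\tilde a_j$ is $O(\epsilon)$-close to the identity for each of the at most $\dim T+1$ nontrivial factors. Hence $\tau\tilde p^\tau(s)\tau^{-1}$ is $O(\epsilon)$-close to the lift of $p(s)$, with a constant independent of $\epsilon$, $C_3$ and $t$.

The map $f$ is a product of $Kl$ factors $\kappa_i(s')$, where $s'\in[0,1]$ depends continuously on $s$. Fix $\tau_0\in T$. Going from left to right, replace each factor by $p_i^\tau(s')$, where $\tau$ is $\tau_i^{-1}\tau_0$ times the image under $\theta$ of the preceding factors. We obtain a map $p\colon[0,1]^l\to P_Q$ with $h|p|\le\beta(p)+C$. Moreover $\tau_0(\bar p)=\pi\circ f'$, where $f'$ is continuous and, for $\epsilon$ small, within distance $1$ of $f$. Since $\tau_0$ is arbitrary and $P\cap T$ is compact, Step 3 shows that $h\ell\le\beta+C$ on $\exp d\pi(\mathcal D)$.

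The set $d\pi(\mathcal D)$ is a translate of $c\cB(t)$ contained in $C\cB(t)$, and on it $-C\le\beta\le Ct$. Take $t=c\eta R$ and use \eqref{boxdoubling}. Since $\sup_\cB\beta\gtrsim R$ by (ii), this set contains a translate of $c_\eta\cB$ on which $\beta\ge c_\eta R$. This proves (iv).
\end{proof}

For $\mu\ge1$, let $\cQ_\beta(\mu)$ be the set of $\exp Y$ such that
\[
Y\in e^\mu\cB_\beta,\qquad|Y|\le e^{\mu+\sqrt{|\beta(Y)|}},\qquad(\beta-\sigma)(Y)\ge c_0|\beta(Y)|-\mu\quad\text{for }\sigma\in\Sigma\setminus\{\beta\}.
\]
These sets belong to one definable family, with $\mu$ and the ellipsoid as parameters.

\begin{lem}\label{runbox}
If $t\le2R$ in Lemma \ref{run}, then $g^0\in\cQ_\beta(C\mu)$. There is $c_1\in(0,1/2)$ such that $\log g^0\in C\mu^n\cB_\beta$ if moreover $\mu\le2c_1\log R$.
\end{lem}

\begin{proof}
Cut the run into $O(\mu)$ clean runs. By \eqref{product}, Lemma \ref{run} and Proposition \ref{box}(ii), $g^0$ is a product of $O(\mu)$ factors, each in $\exp(C\cB)$ or in $W(C\mu)\cap\exp\lie m$. Hence $\log g^0\in e^{C\mu}\cB$, by the Campbell--Hausdorff formula. If $\mu\le2c_1\log R$, all the factors lie in $\exp(C\cB)$ by Proposition \ref{box}(iii), and we get $\log g^0\in C\mu^n\cB$. The other two conditions follow from Lemma \ref{run} and \eqref{cone}, since $ht-\mu\le|\beta(g)|+C\le ht+C'$.
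\end{proof}

\section{Words and volume estimates}\label{sec:vol}

\subsection{Words and their Jacobians}
For $x=(H_1,Y_1,\dots,H_k,Y_k)\in(\lie n\times\lie q)^k$ and $\bs=(\sigma_1,\dots,\sigma_k)\in\Sigma^k$, put
\[
\Phi(x)=\exp H_1\exp Y_1\cdots\exp H_k\exp Y_k,\qquad\chi_\bs(x)=\sum_j\sigma_j(Y_j).
\]
We call $\bs$ \emph{admissible} if it consists of at most $2^n$ constant blocks.

\begin{defn}
A \emph{word} is a sequence $\bb=(\beta_1,\dots,\beta_k)\in\Sigma_0^k$. For $\mu\ge1$, let $\Omega(\bb,\mu)$ be the set of $x$ with $\exp H_j\in W(\mu)$ and $\exp Y_j\in\cQ_{\beta_j}(\mu)$ for all $j$. For $a\ge0$ and $r\in\R$, put
\[
L_a=\max\Big\{\chi_\bb,\ a+\max_{\bs\text{ admissible}}\chi_\bs\Big\},\qquad\cX_r(\bb,\mu,a)=\{\Phi(x):x\in\Omega(\bb,\mu),\ L_a(x)\le hr\}.
\]
\end{defn}

We shall often lengthen a word. Adding a pair $(H,Y)$ at either end of $x$ increases $L_a$ by at most $\max_{\sigma\in\Sigma}\sigma(Y)$.

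All the Jacobians we need are contained in the $\bigwedge\lie g$-valued differential form
\[
\Xi(u_1\wedge\dots\wedge u_j)=\Phi^{-1}d\Phi(u_1)\wedge\dots\wedge\Phi^{-1}d\Phi(u_j),\qquad0\le j\le n.
\]
If the variables are split as $(x,x')$, and $u,u'$ are multivectors in the respective directions, then
\begin{equation}\label{chain}
\Xi_{(x,x')}(u\wedge u')=\big(\Ad(\Phi(x')^{-1})\,\Xi_x(u)\big)\wedge\Xi_{x'}(u').
\end{equation}

\begin{lem}\label{expansion}
There is a unique expansion $\Xi=\sum_\bs e^{\chi_\bs}\Xi_\bs$ in which the forms $\Xi_\bs$ have polynomial coefficients. Only admissible $\bs$ occur, and the degrees of the coefficients are at most a constant $D$ independent of $k$. The form $\Xi_\bs$ takes values in the subspace of weight $\sigma_k$ of $\bigwedge\lie g$. The same holds for $(\Ad(\Phi^{-1})e)\wedge\Xi$, for any $e\in\bigwedge\lie g$.
\end{lem}

\begin{proof}
Choose a basis of $\lie g$ adapted to the weight spaces and to a complete flag of ideals. Order the induced basis of $\bigwedge\lie g$ by degree, and within each degree so that $\Ad(G)$ maps each element into the span of itself and its successors.

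By \eqref{chain}, a coefficient of our form is obtained from $e$ by applying successively the maps $\Ad(\exp(-H_j))$ and $\Ad(\exp(-Y_j))$, and at most $n$ exterior products by vectors with polynomial coordinates. The map $\Ad(\exp(-H_j))$ is unipotent with polynomial entries. On the subspace of weight $\sigma$, the map $\Ad(\exp(-Y_j))$ is $e^{\sigma(Y_j)}$ times such a matrix. The vectors coming from $dY_j$ lie in $\lie q$ and do not change the weight.

Expand the product of these matrices. Each term corresponds to a nondecreasing sequence of basis elements, which changes fewer than $2^n$ times. Only the changes contribute nonconstant polynomials. This gives the expansion. It is unique because exponentials of distinct linear forms are independent over the polynomials.
\end{proof}

For $\beta\in\Sigma_0$, let $e_\beta$ span the top exterior power of $\lie n_+\oplus\lie q$. The subspace of weight $\beta$ is $\bigwedge^{\rm top}\lie n_+\wedge\bigwedge\lie q$. With suitable normalizations, the top degree part of $\Xi$ is the pull-back of the volume form of $G$. The coefficient of $e_\beta$ in $\Xi$ is the pull-back of the volume form of $G/N_-$. Let $\omega^\beta_\bs$ be the coefficient of $e_\beta$ in $\Xi_\bs$.

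Given $\bb$ and $\bs$, call an index $j$ \emph{matching} if $\sigma_j=\beta_j$. Let $\Delta_\bs$ be the positive symmetric linear map which sends the unit ball onto $\cB_{\beta_j}$ in each matching variable $Y_j$, and fixes all the other variables. The norm of a polynomial form will be its supremum on the unit ball. Put
\[
\cJ(\bb)=\max_\bs\|\Delta_\bs^*\Xi_\bs\|,\qquad\cJ^\beta(\bb)=\max_\bs\|\Delta_\bs^*\omega_\bs^\beta\|.
\]
By Proposition \ref{box}(i), both numbers are at most $C_kR^C$.

\begin{prop}\label{upper}
There is $C_4$, independent of $k$, such that the sets $\cX_r=\cX_r(\bb,\mu,a)$ satisfy
\[
\sum_{r\in\zz}e^{-hr}|\cX_r|\le C_ke^{C_4\mu-a/2}\cJ(\bb),\qquad\sum_{r\in\zz}e^{-hr}|\cX_rN_-/N_-|\le C_ke^{C_4\mu-a/2}\cJ^\beta(\bb).
\]
\end{prop}

\begin{proof}
With $\phi=e^{-L_a}$ we have $\sum_re^{-hr}\one_{\cX_r}\lesssim\phi^\Phi$, and likewise in $G/N_-$. We apply Lemma \ref{area} in orthonormal coordinates along the axes of the ellipsoids, and treat each term of the expansion separately.

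Fix an admissible $\bs$, and let $u(x)$ be the sum of $|\beta_j(Y_j)|$ over the nonmatching $j$. On $\Omega(\bb,\mu)$ we have $\chi_\bs-L_a\le\min\{-a,\,k\mu-c_0u\}$. Taking a convex combination, we get
\[
\chi_\bs-L_a\le-\frac a2+\frac\mu2-\frac{c_0u}{2k}.
\]
Also, $x'=\Delta_\bs^{-1}x$ satisfies $|x'|\le C_ke^{\mu+\sqrt u}$. Change variables to $x'$ and split according to the integer part $l$ of $u$. The contribution of $\bs$ is at most
\[
C_k\cJ(\bb)\,e^{(\mu-a)/2}\sum_{l\ge0}e^{-c_0l/(2k)}e^{(D+n)(\mu+\sqrt{l+1})},
\]
with $\cJ^\beta$ in place of $\cJ$ in the second case. The result follows with $C_4=D+n+1$.
\end{proof}

Conversely, the Jacobians are controlled by the volume of a true ball.

\begin{prop}\label{lower}
For every word $\bb$ of length $k$ and every $\beta\in\Sigma_0$, we have $\cJ(\bb)+\cJ^\beta(\bb)\le C_kR\,v(R)$.
\end{prop}

\begin{proof}
We may assume that $R\ge C_k$. We begin with $\cJ^\beta$. Let $\bs_0$ attain the maximum, let $M$ be its set of matching indices, and let $\Delta=\Delta_{\bs_0}$. For $j\in M$, let $Y_j$ range over the set given by Proposition \ref{box}(iv) for $\beta_j$ and $\eta=1/(2k)$. Let all the other variables range over unit balls. Call this domain $\Omega$. Then $\Delta^{-1}\Omega$ contains a ball of radius $c_k$ and lies in the ball of radius $C_k$ at the origin. On $\Omega$,
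\begin{equation}\label{inside}
h\ell(\Phi(x))\le\chi_\bb(x)+C_k\le hR.
\end{equation}

If $j\in M$ and $\sigma\ne\beta_j$, Lemma \ref{convex} gives $(\beta_j-\sigma)(Y_j)\ge c_kR$ on $\Omega$. Hence, on $\Delta^{-1}\Omega$,
\[
\Delta^*\big(e^{-\chi_\bb}\Phi^*\vol_{G/N_-}\big)=\sum_{\bs:\ \sigma_j=\beta_j\text{ for }j\in M}e^{\chi_\bs-\chi_\bb}\Delta^*\omega_\bs^\beta+O_k(R^Ce^{-c_kR}).
\]
The exponents in this sum are distinct and involve only variables fixed by $\Delta$. So the sum belongs to a finite-dimensional space of analytic forms which does not depend on $R$, and $\Delta^*\omega^\beta_{\bs_0}$ is a linear function of it. By compactness, its $L^1$ norm on $\Delta^{-1}\Omega$ is at least $c_k\cJ^\beta(\bb)$. Fubini's theorem, Lemma \ref{area} with $\phi=e^{-\chi_\bb}$, and \eqref{inside} now give
\[
\cJ^\beta(\bb)\le C_k\Big(1+\sum_{r=0}^Re^{-hr}|P(r)N_-/N_-|\Big).
\]
By \eqref{mono}, this is at most $C_kR\,v(R)$.

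We turn to $\cJ$. Fix $\bs$. If there is no matching index, then $\|\Delta_\bs^*\Xi_\bs\|\le C_k$. Otherwise let $j$ be the last one, and put $\beta=\beta_j$. By \eqref{chain}, we lose only a factor $C_k$ by truncating $\bb$ and $\bs$ after $j$. The truncated form takes values in $\bigwedge^{\rm top}\lie n_+\wedge\bigwedge\lie q$. Append the letter $\beta$ to both sequences. By \eqref{chain}, every component of the truncated form is recovered from the new form $\omega^\beta$, by setting the new variables equal to zero and inserting vectors in the new $\lie q$-directions. So the first part applies.
\end{proof}

\subsection{Coding of paths}

\begin{defn}
Let $\gamma$ be a path of length $r$. Its \emph{defect} is the least integer $m\ge1$ for which $\gamma$ can be cut into at most $2^n$ pieces, with endpoints $g_j$, so that $\sum_j\sigma_j(g_j)\ge hr-m$ for some $\sigma_j\in\Sigma$. We let $E_{r,m}$ be the set of endpoints of the paths of length $r$ and defect $m$.
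\end{defn}

A piece with $\sigma_j\notin\Sigma_0$ has length $O(m)$. Hence a path of defect $m$ is a concatenation of at most $2^n$ runs, each of excess $O(m)$.

\begin{lem}\label{coding}
There is a finite set of words, independent of $R$, such that for $r\le2R$ and all $m$
\[
E_{r,m}\subset\bigcup_\bb\cX_{r+C}\Big(\bb,\ \frac m{4C_4}+C,\ m\Big).
\]
Moreover, for all $r$ and $m$,
\begin{equation}\label{crude}
|UE_{r,m}|\lesssim(1+r)^Ce^{hr-m/4}.
\end{equation}
\end{lem}

\begin{proof}
Given $\epsilon>0$, cut the path into at most $C_\epsilon$ runs of excess at most $\epsilon m+C$. Write the endpoint of the $j$-th run as $g_j^+g_j^0g_j^-$, in the decomposition attached to that run. Put $\exp H_j=g_{j-1}^-g_j^+$ and $\exp Y_j=g_j^0$, and add a last pair with $Y=0$ for the final factor. Fix $\epsilon$ small. By Lemmas \ref{run} and \ref{runbox}, the resulting $x$ lies in $\Omega(\bb,m/(4C_4)+C)$. We have $\chi_\bb(x)\le hr+C$. By the minimality of the defect, $\chi_\bs(x)\le hr-m+C$ for every admissible $\bs$. This proves the inclusion.

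For \eqref{crude}, add a first pair to account for $U$, take $R\approx1+r$, and apply Proposition \ref{upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{decay}]
By \eqref{cone}, $\delta\ge cr-Cm$ on $E_{r,m}$. Fix a small $\eta>0$ and write $V(r)^{-1}\one_{P(r)}=k_1+k_2$, where $k_1$ is the part on which $\bar p\in E_{r,m}$ for some $m\le\eta r$. Convolution with $k_1$ has norm $\int k_1e^{-\delta}\lesssim e^{-cr}$ on $L^\infty$. By \eqref{crude} and \eqref{mono}, convolution with $k_2$ has norm $O(e^{-cr})$ on $L^1$. Both operators are contractions on $L^1$ and on $L^\infty$, because $P(r)$ is symmetric. Interpolation and \eqref{transfer} give the result.
\end{proof}

\subsection{Terminal directions}
The next result tells us what happens when a path leaves the direction $\beta$ shortly before its end. Differentiating $g=(g^+g^0)g^-$, we see that the top degree part of $(\Ad(\Phi^{-1})e_\beta)\wedge\Xi$ is $e^{\beta\circ\Phi}(\Phi^-)^*\vol_{N_-}$. By Lemma \ref{expansion},
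\begin{equation}\label{theta}
(\Phi^-)^*\vol_{N_-}=\sum_\bs e^{\chi_\bs-\beta\circ\Phi}\,\vartheta_\bs^\beta,
\end{equation}
where the $\vartheta^\beta_\bs$ have polynomial coefficients of degree at most $D$.

\begin{defn}
We call $\beta\in\Sigma_0$ \emph{terminal} if $\vartheta_\bs^\beta=0$ for every $\bs$, of any length, with an entry in $\Sigma_0\setminus\{\beta\}$. For $\nu\ge1$, we let $\cN_\nu$ be the closure of the set of all $(gu)^-$, where $u\in U$ and $g$ is the endpoint of a $\beta$-run of excess at most $\nu$.
\end{defn}

By Lemma \ref{run}, $\cN_\nu\subset N_-\cap W(C\nu)$.

\begin{prop}\label{dichotomy}
Let $\beta\in\Sigma_0$.
\begin{enumerate}[label=(\roman*)]
\item If $\beta$ is terminal, then $|\cN_\nu B_-|\lesssim e^{(1-c)\nu}$, where the measure is that of $N_-$.
\item If $\beta$ is not terminal, then $\cJ^\beta(\bb)\le C_kv(R)$ for every word $\bb$ of length $k$.
\end{enumerate}
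\end{prop}

\begin{proof}
(i) Let $g'$ be the endpoint of the last $\lceil C\nu\rceil$ steps of the run, or of the whole run if it is shorter. If $C$ is large, \eqref{product} and Lemma \ref{run} show that $(gu)^-\in(g'u)^-B_-$. So it suffices to bound the measure of the set of all $(g'u)^-$ with $u\in UB_-(3)$.

Cut the shortened run into at most $C_\epsilon$ pieces of excess at most $\epsilon\nu+C$. As in Lemma \ref{coding}, write $g'u=\Phi(x)$. Lemma \ref{run} gives
\[
|x|\le C_\epsilon\nu^Ce^{C\epsilon\nu}.
\]
Consider a piece of length $t_j$ and excess $\nu_j$, and let $\sigma\in\Sigma\setminus\Sigma_0$. Then
$(\sigma-\beta)(Y_j)\le\nu_j-ct_j+C\le(1-c')\nu_j+C$, since $\nu_j\le2ht_j+C$. As $\beta$ is terminal, it follows that
\[
(\chi_\bs-\beta\circ\Phi)(x)\le(1-c')\nu+C_\epsilon\qquad\text{whenever }\vartheta^\beta_\bs\ne0.
\]
Apply Lemma \ref{area} to $\Phi^-$, with $\phi=1$, on the set defined by the last two displays. By \eqref{theta}, the image has measure at most $C_\epsilon e^{(1-c')\nu}(\nu^Ce^{C\epsilon\nu})^{D+n}$. Now take $\epsilon$ small.

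(ii) Fix $\bs'$ such that $\vartheta=\vartheta_{\bs'}^\beta\ne0$ and some $\sigma_j'$ lies in $\Sigma_0\setminus\{\beta\}$. Fix a word $\bb'$ of the same length for which $j$ is matching. Put $\Delta=\Delta_{\bs'}$ and $\chi=\chi_{\bs'}-\beta\circ\Phi$. We claim that $\|\Delta^*\vartheta\|\gtrsim R$.

The form \eqref{theta} is closed. By the independence of exponentials, so is $e^\chi\vartheta$. Thus $d\chi\wedge\vartheta=-d\vartheta$, and the part $\vartheta_0$ of $\vartheta$ with coefficients of highest degree satisfies $d\chi\wedge\vartheta_0=0$. By Proposition \ref{box}(ii) and \eqref{cone}, applied to $\sigma_j'$, the linear form $\chi\circ\Delta$ has norm at least $cR$. Choose orthonormal coordinates which diagonalize $\Delta$, with $|\partial_1(\chi\circ\Delta)|\gtrsim R$. We can write $\vartheta_0=d\chi\wedge\vartheta_1$, where $\vartheta_1$ does not contain $dx_1$. Necessarily $\|\vartheta_1\|\gtrsim1$. The eigenvalues of $\Delta$ are at least $1$, so the terms containing $dx_1$ give
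\[
\|\Delta^*\vartheta\|\gtrsim\|\Delta^*\vartheta_0\|\gtrsim R\|\Delta^*\vartheta_1\|\gtrsim R.
\]

Now let $\omega_\bs^\beta\ne0$. Then $\sigma_k=\beta$, and the part of $\Xi_\bs$ of degree $\dim(G/N_-)$ is $\omega_\bs^\beta e_\beta$. By \eqref{chain}, $\omega_\bs^\beta\wedge\vartheta$ is one of the bihomogeneous components of $\Xi_{\bs\bs'}$. Hence $R\,\cJ^\beta(\bb)\le C_k\cJ(\bb\bb')$, and Proposition \ref{lower} completes the proof.
\end{proof}

\section{A weak type estimate along a flow}\label{sec:flow}

For a family $\cZ=(\cZ_r)_{r\in\zz}$ of subsets of $G$, let $\wk\cZ$ be the quasinorm of the operator
\[
f\mapsto\big(e^{-hr}f*\one_{\cZ_r}\big)_{r\in\zz}
\]
from $L^1(G)$ to $L^{1,\infty}(G\times\zz)$. Sets that are not specified are empty. Clearly $\wk\cZ\le\sum_re^{-hr}|\cZ_r|$. The following lemma will allow us to gain a factor $R$ over this bound.

\begin{lem}\label{markov}
Let $\Pi_j$ be positive operators of norm at most $1$ on $L^1$ and at most $1/2$ on $L^\infty$. Let $0\le u_0\in L^1$ and $u_j=\Pi_ju_{j-1}$. Then $\sum_{j\ge0}|\{u_j>\lambda\}|\le3\|u_0\|_1/\lambda$ for every $\lambda>0$.
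\end{lem}

\begin{proof}
We have $(u_j-\lambda/2)_+\le\Pi_j(u_{j-1}-\lambda)_+$. Hence
\[
\frac\lambda2|\{u_j>\lambda\}|\le\int(u_j-\lambda/2)_+-\int(u_j-\lambda)_+\le\int(u_{j-1}-\lambda)_+-\int(u_j-\lambda)_+ ,
\]
and the right-hand side telescopes.
\end{proof}

Fix $\beta\in\Sigma_0$ and a clean $\beta$-run $\gamma$ of length $R$. Put
\[
\zeta(s)=\gamma(s)^0,\qquad Z=\frac{h}{\beta(\zeta(R))}\log\zeta(R),\qquad\Lambda=\lceil\log^3R\rceil.
\]
Then $\beta(Z)=h$, $RZ\in C\cB_\beta$, and $(\beta-\sigma)(Z)\ge c_0h$ for $\sigma\in\pm\Sigma\setminus\{\beta\}$. The flow of $Z$ is definable, but we only know that $|Z|\le R^C$. The sequence $\zeta$ has bounded steps, but we have no control on its complexity. We therefore use $Z$ over long times and $\zeta$ over short ones. For $r\in\zz$, let $s(r)\in[\Lambda,2\Lambda)$ be congruent to $r$ modulo $\Lambda$, and put
\[
\xi(r)=\exp\big((r-s(r))Z\big)\,\zeta(s(r)).
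\]
Note that $\beta(\xi(r))=hr+O(1)$.

\begin{prop}\label{flow}
Let $\cX_r=\cX_r(\bb,\mu,a)$, where $\bb$ has length $k$, and let $1\le\nu\le\log R$. Put $\cZ_r=\cX_{r-s(r)}\,\zeta(s(r))\,\cN_\nu$ for $0\le r\le3R$. Then
\[
\wk\cZ\le C_k\,\nu\,|\cN_\nu B_-|\,e^{C_4\mu-a/2}\,\frac{1+\cJ^\beta(\bb\beta)}R.
\]
\end{prop}

\begin{proof}
Choose $\epsilon=e^{-C\nu}$ such that $B_-(2\epsilon)\cN_\nu\subset\cN_\nu B_-$. By Lemma \ref{run}, we can choose $\varrho=e^{c\Lambda}$ such that
\begin{equation}\label{shrink}
B_-(3\varrho)\,\zeta(s)\subset\zeta(s)B_-(\epsilon),\qquad\Lambda\le s<2\Lambda.
\end{equation}

\textsc{Step 1}: choice of the orbits. For $y\in N_+Q\cong G/N_-$, consider
\[
\mathcal F_y=\{(t,z)\in[-R,3R]\times N_-:\ yz\exp(tZ)\in\cX_t\}.
\]
Let $\mathcal Y$ be the set of $y$ with $\mathcal F_y\ne\emptyset$. For $R\le s\le6R$ we have $\exp(sZ)\in\cQ_\beta(C)$. So $\mathcal Y\exp(rZ)\subset\cX_r(\bb\beta,\mu+C,a)N_-$ for every $r\in[4R,5R]$. Proposition \ref{upper} gives
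\begin{equation}\label{base}
R\,|\mathcal Y|\le C_ke^{C_4\mu-a/2}\cJ^\beta(\bb\beta).
\end{equation}

Decompose each $\mathcal F_y$ into at most $C_k$ cells, definably in $y$, with $t$ as the first coordinate. If the $i$-th cell contains points with $t\in\Lambda\zz$, choose one with the least such $t$, and call its second coordinate $z_i(y)$. By definable choice, we may take $z_i$ to be a Borel function on a Borel subset of $\mathcal Y$.

The part of a cell on which the first coordinate is at most $t$ is path connected. Put
\[
\widehat\cX_t=\bigcup_{0\le s\le4R}\cX_{t-s}\exp(sZ).
\]
It follows that, for $t\in\Lambda\zz\cap[-R,3R]$, every point $yz\exp(tZ)$ of $\cX_t$ is joined to one of the points $yz_i(y)\exp(tZ)$ by a curve in $\widehat\cX_t\cap y\exp(tZ)N_-$. Call the point \emph{near} if its distance in this coset from some $yz_i(y)\exp(tZ)$ is less than $\varrho$, and \emph{far} otherwise. Accordingly, write $\cZ_r=\cZ_r^{\rm near}\cup\cZ_r^{\rm far}$.

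\textsc{Step 2}: the far points. Let $t=r-s(r)$. In a given coset of $N_-$, take a maximal $3\varrho$-separated set of far points of $\cX_t$. From each of them starts an arc in $\widehat\cX_t$, which we stop when it reaches distance $\varrho$. The unit neighbourhoods of these arcs in the coset are disjoint, and each has measure at least $c\varrho$. So the number of chosen points is at most $C/\varrho$ times the measure of $\widehat\cX_tB_-$ in that coset. Using \eqref{shrink} and integrating over $G/N_-$, we get
\[
e^{-hr}|\cZ_r^{\rm far}|\lesssim\varrho^{-1}|\cN_\nu B_-|\,e^{-ht}|\widehat\cX_tB_-|.
\]
Now $\widehat\cX_tB_-\subset\cX_t(\bb\beta\beta,\mu+C\log R,a)$. By Proposition \ref{upper},
\[
\wk{\cZ^{\rm far}}\le C_kR^C\varrho^{-1}|\cN_\nu B_-|\,e^{C_4\mu-a/2}.
\]
This is enough, because $\varrho$ exceeds every fixed power of $R$.

\textsc{Step 3}: the near points. Let $\varpi$ be the sum over $i$ of the images of the measure $dy$ under $y\mapsto yz_i(y)$. Its mass is at most $C_k|\mathcal Y|$. Let $\upsilon$ be the Haar measure of $N_-$ restricted to $B_-(\epsilon)\cN_\nu$, and let $\langle g\rangle$ be the point mass at $g$. By \eqref{shrink}, $\cZ_r^{\rm near}$ is covered by the sets $yz_i(y)\xi(r)B_-(\epsilon)\cN_\nu$. The map $y\mapsto y\xi(r)$ multiplies the measure of $G/N_-$ by $e^{hr+O(1)}$. Therefore
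\[
e^{-hr}\one_{\cZ_r^{\rm near}}\lesssim\varpi*\langle\xi(r)\rangle*\upsilon .
\]
In view of \eqref{base}, it remains to prove that
\begin{equation}\label{tube}
\big\|(f*\langle\xi(r)\rangle*\upsilon)_{0\le r\le3R}\big\|_{1,\infty}\lesssim\nu\,|\cN_\nu B_-|\,\|f\|_1,\qquad f\ge0.
\end{equation}

Let $K$ be a large constant integer. Divide the values of $r$ into $O(\nu)$ classes, according to the residues of $r$ modulo $K\lceil\nu\rceil$ and of $(r-s(r))/\Lambda$ modulo $K$. It suffices to treat one class $r_0<r_1<\cdots$, since different classes occupy disjoint parts of $G\times\zz$. Each step $q_j=\xi(r_{j-1})^{-1}\xi(r_j)$ has one of the forms
\[
\zeta(s)^{-1}\zeta(s+K\lceil\nu\rceil),\qquad\zeta(s)^{-1}\exp(tZ)\zeta(s')\quad\text{with }t\ge K\Lambda\text{ and }s,s'<2\Lambda .
\]
By \eqref{cone}, in both cases $\delta(q_j)\ge1$ and $\|\Ad(q_j^{-1})|_{\lie n_-}\|\le e^{-cK\nu}$, if $K$ is large. In the second case we use the bound $e^{C\Lambda}R^Ce^{-ct}$ for this norm.

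Let $\upsilon'$ be the normalized Haar measure on $\cN_\nu B_-$. Lemma \ref{markov} applies to $u_0=f*\langle\xi(r_0)\rangle*\upsilon'$ and $\Pi_ju=u*\langle q_j\rangle*\upsilon'$, because $\Pi_j$ has norm $e^{-\delta(q_j)}$ on $L^\infty$. Moving the point masses to the left, we find
\[
u_j=f*\langle\xi(r_j)\rangle*\upsilon_j*\upsilon',
\]
where $\upsilon_j$ is a probability measure on $N_-$. It is supported in the ball of radius $\sum_{l\ge1}e^{C\nu-lcK\nu}$, which is less than $\epsilon$ for large $K$. By the choice of $\epsilon$, we have $\upsilon\le|\cN_\nu B_-|\,\upsilon_j*\upsilon'$. This proves \eqref{tube}.
\end{proof}

\section{The maximal theorem}\label{sec:proof}

\subsection{One dyadic range of radii}

\begin{prop}\label{block}
For large $R$, we have $\wk{(E_r)_{R/2\le r\le2R}}\lesssim v(R)$.
\end{prop}

\begin{proof}
By \eqref{crude}, the paths of defect greater than $C\log R$ contribute $O(1)$, if $C$ is large. This is $O(v(R))$ by \eqref{mono}.

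Any other path, of length $r\in[R/2,2R]$, is a concatenation of $O(\log R)$ clean runs. Take the last one of length at least $\Lambda^2$, and say that it is a $\beta$-run. If $\beta$ is terminal, prolong this run until the path ends, or until one more step would make its excess greater than $c_1\log R$. If $\beta$ is not terminal, leave the run as it is. The endpoint of the path is now $g_1g_2g_3$, where $g_2$ is the endpoint of our run.

Let $m$ be the defect of the first part. Let $\nu\ge1$ be the least integer bounding the excess of the second part, and $r_2\ge\Lambda^2$ its length. Let $j$ be the length of the third part. Then $j\le\Lambda^3$, and one of the following holds:
\begin{enumerate}[label=(\alph*)]
\item $\beta$ is terminal, and either $j=0$ or $\nu\ge c_1\log R-C$;
\item $\beta$ is not terminal, and $\nu\le C$.
\end{enumerate}

Let $u\in U$. We have $(g_2u)^-\in\cN_\nu$. The second part begins with a clean run of length at least $\Lambda^2$, so $(g_2u)^+\in W(C)$ by \eqref{product} and Lemma \ref{run}. For $\Lambda\le s<2\Lambda$, put $q=(g_2u)^0\zeta(s)^{-1}$. By Lemma \ref{runbox} and \eqref{cone},
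\[
\log q\in C\nu^C\cB_\beta,\qquad\beta(q)=h(r_2-s)-\nu+O(1),\qquad(\beta-\sigma)(q)\ge2c_0hr_2-C\Lambda\ge c_0\beta(q)
\]
for $\sigma\in\Sigma\setminus\{\beta\}$. Also $|\log q|\le R^C\le e^{\sqrt{\beta(q)}}$. Thus $q\in\cQ_\beta(C\log(2\nu))$.

Code $g_1$ by a word $\bb$ as in Lemma \ref{coding}, and append the pair given by $(g_2u)^+$ and $q$. Put $r'=r-j-\lfloor\nu/h\rfloor+C$, with $C$ a large integer, and take $s=s(r')$. We obtain
\[
g_1g_2U\subset\cZ_{r'},
\]
where $\cZ$ is the family of Proposition \ref{flow} for the word $\bb\beta$, with $a=m$ and $\mu=m/(4C_4)+C\log(2\nu)$.

Next we account for $g_3\in E_j$. A maximal packing argument and \eqref{crude} give a cover of $E_j$ by at most $e^{C(1+j)}$ sets $Uw_i$, with
\[
\sum_ie^{\delta(w_i)}\lesssim|UE_j|\lesssim(1+j)^Ce^{hj}.
\]
Then $g_1g_2g_3\in\bigcup_i\cZ_{r'}w_i$. Right translation by $w_i$ multiplies $\wk\cdot$ by $e^{\delta(w_i)}$, and the shift from $r'$ to $r$ multiplies it by $O(e^{-hj-\nu})$. By \eqref{SW} and Proposition \ref{flow}, the endpoints with given data $(\beta,\bb,m,\nu,j)$ lie in a family of quasinorm at most
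\[
C(1+j)^C\nu^Ce^{-m/4}\;e^{-\nu}|\cN_\nu B_-|\;\frac{1+\cJ^\beta(\bb\beta\beta)}R.
\]

In case (a) we have $j\lesssim\nu^9$. By Propositions \ref{lower} and \ref{dichotomy}(i), the bound is $O(\nu^Ce^{-c\nu-m/4}v(R))$. In case (b), Proposition \ref{dichotomy}(ii) shows that it is $O(\Lambda^CR^{-1}e^{-m/4}v(R))$. There are boundedly many $\beta$ and $\bb$. Summing over $j$, $\nu$ and $m$ by means of \eqref{SW}, we obtain the result.
\end{proof}

We are now in a position to put the ranges together.

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal M_if=\sup\{A_r|f|:2^i\le r\le2^{i+1}\}$, for $i\ge0$. In a given large dyadic range, choose the integer $R$ at which $v$ is smallest. For the integers $r$ in that range, $V(r)^{-1}\le e^{-hr}/v(R)$. By Proposition \ref{block}, \eqref{transfer2} and \eqref{transfer}, the operators $\mathcal M_i$ are of weak type $(1,1)$ uniformly in $i$. The finitely many small values of $i$ cause no difficulty, since each $\mathcal M_i$ is bounded on $L^1$. By Theorem \ref{decay}, there is $b>0$ such that $\|\mathcal M_i\|_{L^2\to L^2}^2\lesssim e^{-2b2^i}$.

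As $X$ is locally doubling, $\sup_{r\le1}A_r|f|$ satisfies the weak type estimate. Let $0\le f\in L^1(X)$ and $u=A_1f$. Since $A_rf\lesssim A_{r+1}u$ for $r\ge1$, it is enough, by homogeneity, to prove that
\[
\vol\Big\{\sup_i\mathcal M_iu>2\Big\}\lesssim\|f\|_1.
\]
For each $i$, write $u=u_i'+u_i''+u_i'''$ by restricting $u$ to the sets
\[
\{u\le e^{b2^i}\},\qquad\{e^{b2^i}<u\le e^{K2^i}\},\qquad\{u>e^{K2^i}\},
\]
where $K$ is a large constant. The $L^2$ estimate gives $\vol\{\mathcal M_iu_i'>1\}\lesssim e^{-b2^i}\|f\|_1$. The weak type estimate gives $\vol\{\mathcal M_iu_i''>1\}\lesssim\|u_i''\|_1$. The middle sets have bounded overlap, so $\sum_i\|u_i''\|_1\lesssim\|f\|_1$.

Finally, a $2$-separated subset of $\{u>e^{K2^i}\}$ has at most $Ce^{-K2^i}\|f\|_1$ points. So $\mathcal M_iu_i'''$ vanishes outside that many balls of radius $2^{i+1}+2$. Their total measure is $O(e^{-2^i}\|f\|_1)$ if $K$ is large. Summing the three estimates over $i$ gives the weak type $(1,1)$ bound. The $L^p$ bounds follow by interpolation.
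\end{proof}

\subsection{Lie groups and the role of the hypotheses}

\begin{proof}[Proof of Corollary \ref{groups}]
Suppose that a left-invariant metric on $H$ has no spectral gap. Then there are unit vectors $f_j\in L^2(H)$ with $\|\nabla f_j\|_2\to0$, and so $\|f_j(\cdot\,g)-f_j\|_2\to0$ uniformly for $g$ in compact sets. Right translations multiply the $L^2$ norm by a power of the modular function, so $H$ is unimodular. Its regular representation then has almost invariant vectors, so $H$ is amenable. In all other cases Theorem \ref{main} applies.
\end{proof}

Neither hypothesis of Theorem \ref{main} can be omitted. Str\"omberg \cite{St} constructed a simply connected surface of pinched negative curvature, hence with a spectral gap, on which $\mathcal M$ is unbounded on $L^p$ for $p$ close to $1$. The group $\mathrm{Sol}$ is homogeneous, and the weak type estimate fails on it by \cite{Fu}. By contrast, Theorem \ref{main} applies to the Riemannian product of $\mathrm{Sol}$ and the hyperbolic plane.

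Connected Lie groups of polynomial growth are doubling. Hence, among connected Lie groups with left-invariant Riemannian metrics, the maximal theorem can fail only on those which are amenable, unimodular and of exponential growth. We do not determine for which groups and metrics in this last class it does fail.

\end{document}
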